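\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\HH{{\mathbb H}}
\def\CC{{\mathbb C}}
\def\cH{{\mathcal H}}
\def\cV{{\mathcal V}}
\def\fa{{\mathfrak a}}
\def\fk{{\mathfrak k}}
\def\fe{{\mathfrak e}}
\def\tr{{\rm tr}\,}
\def\ad{{\rm ad}\,}
\def\dist{{\rm dist}}
\def\sys{{\rm sys}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title{K\"ahler-Einstein metrics on moduli spaces of stable bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

In this paper, we prove that in every rank, the Fano manifold of stable bundles with fixed determinant over a general curve of large genus is K\"ahler-Einstein. The main new ingredient is a lower bound for the first eigenvalue of its natural metric, which tends to infinity along suitable sequences of curves.

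Let $\Sigma$ be a compact Riemann surface of genus $g\ge 2$, let $r\ge2$, and let $L$ be a line bundle of degree prime to $r$. The moduli space $M=SU_\Sigma(r,L)$ of stable bundles of rank $r$ and determinant $L$ is a Fano manifold of dimension $n=(r^2-1)(g-1)$ \cite{Ra}. It has no non-zero holomorphic vector fields \cite{NR}. By the work of Tian \cite{T97,T15} and Chen-Donaldson-Sun \cite{CDS}, it has a K\"ahler-Einstein metric exactly when it is K-stable. Whether this happens was asked by Keller \cite[Question 1.3]{Ke} and by Xu-Zhuang \cite[Problem 9(1)]{XZ}. We prove

\begin{theo}\label{th:main}
For each $r\ge2$ there is a $g_0(r)$ with the following property. For every $g\ge g_0(r)$, there is a non-empty Zariski open set of curves $\Sigma$ of genus $g$ such that $SU_\Sigma(r,L)$ admits a K\"ahler-Einstein metric, and is K-stable, for every $L$ of degree prime to $r$.
\end{theo}

Earlier approaches are algebraic and concern rank two. Keller \cite{Ke} treated a general curve of genus $g\ge3$ by degeneration. Cheltsov-Ross \cite{CR} recently treated every curve of genus $g\geq 3$, using the Prym varieties fixed by the $2$-torsion of the Jacobian. In higher rank the tangent bundle is known to be stable (see \cite{WW}), but I know of no published case of K-stability. Theorem \ref{th:main} does not settle the whole question: it leaves open special curves and small genus, and I do not compute $g_0(r)$.

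Our approach is to use Aubin's continuity method
\begin{equation}\label{eq:aubin}
(\omega+\sqrt{-1}\,\partial\bar\partial\varphi)^n\,=\,e^{h-t\varphi}\,\omega^n .
\end{equation}
Here $[\omega]=2\pi c_1(M)$ and, with $\mu$ the probability measure proportional to $\omega^n$,
$${\rm Ric}(\omega)-\omega\,=\,\sqrt{-1}\,\partial\bar\partial h,\qquad \int_M e^h\,d\mu=1 .$$
We start from the $L^2$-metric on $M$. As $n$ grows with $g$, the estimates which make the method work have to be independent of the dimension.

The curves we use are described by hyperbolic geometry. Write $\Sigma=\Gamma\backslash\HH$ and put
\begin{equation}\label{eq:e}
T=16\log g,\qquad \fe(x)\,=\sum_{\gamma\neq1,\ \dist(x,\gamma x)\le 20T} e^{-\dist(x,\gamma x)} .
\end{equation}
Thus $\fe$ is a function on $\Sigma$ which counts geodesic loops.

\begin{defi}\label{def:adm}
A sequence of closed hyperbolic surfaces is admissible if their systoles tend to infinity, their first non-zero Laplace eigenvalues are at least $1/8$, and both $\sup_\Sigma\fe$ and $\int_\Sigma\fe^2$ tend to $0$.
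\end{defi}

Let $\lambda_1(\omega)$ be the first non-zero eigenvalue of $-\Delta$, where $\Delta={\rm tr}_\omega\sqrt{-1}\,\partial\bar\partial$. Our main technical result is the following.

\begin{theo}\label{th:est}
Fix $r$. Along any admissible sequence, the $L^2$-metrics $\omega\in2\pi c_1(M)$ on $M=SU_\Sigma(r,L)$ satisfy
$$\lambda_1(\omega)\to\infty\qquad{\rm and}\qquad\int_M h^2\,(1+e^{2h})\,d\mu\to0 .$$
Consequently, all but finitely many of these $M$ admit K\"ahler-Einstein metrics.
\end{theo}

Results on random surfaces provide an admissible sequence containing every large genus. There are also explicit examples.

\begin{coro}\label{co:arith}
Fix $r\ge2$ and $\epsilon>0$. If $g$ is sufficiently large, $\sys(\Sigma)\ge(1+\epsilon)\log g$ and $\lambda_1(\Sigma)\ge1/8$, then $SU_\Sigma(r,L)$ admits a K\"ahler-Einstein metric.
\end{coro}

This applies to principal congruence covers of large level of a compact Shimura curve over ${\mathbb Q}$. They have systole at least $\frac43\log g-O(1)$ by Buser-Sarnak \cite{BS}, and $\lambda_1\ge3/16$ by the theorems of Selberg and Jacquet-Langlands.

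The paper is organized as follows. In Section 2, we show that the two estimates in Theorem \ref{th:est} give the $C^0$-estimate for \eqref{eq:aubin}. In Section 3, we estimate heat kernels of flat bundles and the gradient of $h$. These estimates deteriorate near almost reducible connections, and in Section 4 we control that region by a Hardy inequality. Section 5 contains the eigenvalue estimate. In Section 6, we prove the results stated above. Admissible sequences are constructed in the Appendix.

\section{The $C^0$-estimate}

In this section, $M$ is any Fano manifold and $\omega$ is any K\"ahler metric in $2\pi c_1(M)$. Eigenvalue gaps have been used before to produce K\"ahler-Einstein metrics, see \cite{PS,Zh,GPS}. We need a version whose constant does not depend on $M$ or on its dimension.

\begin{prop}\label{pr:crit}
There is an absolute constant $\epsilon>0$ such that $M$ admits a K\"ahler-Einstein metric whenever
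\begin{equation}\label{eq:hyp}
\lambda_1(\omega)\ge\epsilon^{-1}\qquad{\rm and}\qquad\int_M h^2\,(1+e^{2h})\,d\mu\le\epsilon .
\end{equation}
\end{prop}

\begin{proof}
We recall the standard facts on \eqref{eq:aubin} \cite{Ya,Au,T87}. There is a continuous family of smooth solutions $\varphi_t$ starting at $t=0$. The corresponding metrics satisfy ${\rm Ric}(\omega_t)\ge t\,\omega_t$. The family reaches $t=1$ provided that $\sup\varphi_t$ stays bounded for $t$ bounded away from $0$.

Put $m=e^{-20}$. We claim that for small $\epsilon$, the $\mu$-median of $t\varphi_t$ is never equal to $m$. Let us first see that this suffices. A continuous function on $M$ has a unique median, which depends continuously on the function. So the median of $t\varphi_t$ stays below $m$. Since $\Delta\varphi_t\ge-n$, Green's formula gives $\int(\sup\varphi_t-\varphi_t)\,d\mu\le C(\omega)$. Hence $\sup\varphi_t\le m/t+2C(\omega)$, as required.

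Suppose that $u=t\varphi_t$ has median $m$ for some $t\in(0,1]$. Below, $o(1)$ refers to $\epsilon\to0$ and is uniform in all other data. Applying $1-y^{-1}\le\log y\le y-1$ to the eigenvalues of $\omega_t$ with respect to $\omega$, we get
\begin{equation}\label{eq:two}
\Delta u=t\,(h-u+R)\ \ {\rm with}\ R\ge0,\qquad\quad \Delta_t u\le t\,(h-u),
\end{equation}
where $\Delta_t$ is the Laplacian of $\omega_t$.

First we show that $u$ is close to $m$ in $\mu$-measure. If $w$ vanishes on a set of measure at least $1/2$, then \eqref{eq:hyp} gives $\|w\|^2\le2\epsilon\|\partial w\|^2$ in $L^2(\mu)$. For $w=(u-m)_+$, the equation in \eqref{eq:two} gives
$$\|\partial w\|^2\,\le\,\|w\|\,(\|w\|+m+\|h\|),$$
so $\|w\|=o(1)$. Integrating the same equation, we find
$$\int R\,d\mu+\int(m-u)_+\,d\mu\,=\,m+\int(w-h)\,d\mu\,\le\,1 .$$
Now test it against $w'=\min\{(m-u)_+,1\}$:
$$\|\partial w'\|^2\,=\,t\int w'\,(h-u+R)\,d\mu\,\le\,2 .$$
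So $\|w'\|=o(1)$ as well. Thus $u\to m$ and $h\to0$ in $\mu$-measure.

Next we use $\nu=e^{h-u}\mu$, the normalized volume of $\omega_t$. By \eqref{eq:hyp}, $e^h$ is bounded in $L^2(\mu)$, so $e^{h-u}$ is uniformly integrable on $\{u\ge-2\}$. It follows that
\begin{equation}\label{eq:p}
p:=\nu(u<-1)=1-e^{-m}+o(1),\qquad \nu(u<-2)=1-e^{-m}+o(1).
\end{equation}
In particular, $0<p\le e^{-20}$. Put $v=(-u-1)_+$. We apply in turn Jensen's inequality on $\{v>0\}$, the Bakry-\'Emery logarithmic Sobolev inequality for ${\rm Ric}\ge t$ \cite{BE}, and the inequality in \eqref{eq:two}:
$$20\int v^2d\nu\,\le\int v^2\log\frac{v^2}{\int v^2d\nu}\,d\nu\,\le\,\frac4t\int|\partial v|_{\omega_t}^2\,d\nu\,\le\,4\int v\,(v+1+h)\,d\nu .$$
Clearly, $\int v\,d\nu\le\int v^2d\nu+p$. On $\{h>v>0\}$ we have $vh\,d\nu\le h^2e^{2h+1}d\mu$, so $\int vh\,d\nu\le\int v^2d\nu+3\epsilon$. Therefore,
$$2\,\nu(u<-2)\,\le\,2\int v^2d\nu\,\le\,p+3\epsilon .$$
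This contradicts \eqref{eq:p} for small $\epsilon$, and the claim is proved.
\end{proof}

\section{The $L^2$-metric and its Ricci potential}

From now on, $\Sigma$ runs through an admissible sequence; in particular, $g\to\infty$. We omit its index and discard finitely many terms whenever needed. The constants $c,C>0$ depend only on $r$. The symbol $o(1)$ denotes a quantity tending to $0$ along the sequence, uniformly in the points and connections under consideration. Integrals over $\Sigma$ use the hyperbolic area, and integrals over $M$ use $\mu$.

We first recall the gauge theoretic description of $M$ \cite{NS,AB}. Fix a Hermitian bundle $E$ of rank $r$ and determinant $L$. Put $\fk=\mathfrak{su}(r)$ and $\fa=\mathfrak{su}(E)$, with the inner product $-\tr(ab)$. Then $M$ is the space of projectively flat unitary connections $A$ inducing a fixed connection on $L$, modulo gauge transformations of determinant one. Each $A$ makes $\fa$ a flat bundle without non-zero parallel sections. We write $d=d_A$ and $\Box=d^*d$ on sections of $\fa$, and $G=\Box^{-1}$. Let $\phi_i$ be orthonormal eigensections of $\Box$, with eigenvalues
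$$0<\tau=\tau_1\le\tau_2\le\cdots .$$

The tangent space of $M$ at $A$ is the space $\cH$ of harmonic $\fa$-valued $1$-forms. Its $L^2$-metric is K\"ahler, and $T^{1,0}M$ consists of the harmonic $(0,1)$-forms. The orthogonal projection onto $\cH$ is
\begin{equation}\label{eq:P}
P\eta=\eta-du-*dv,\qquad u=Gd^*\eta,\quad v=-Gd^*{*\eta}.
\end{equation}
A vector field $Z$ on $M$ is a gauge equivariant map $A\mapsto Z(A)\in\cH$. If $D_\alpha$ denotes ordinary differentiation in the direction $\alpha\in\cH$, then $P(D_\alpha Z)$ is the Levi-Civita derivative, since it is metric and torsion-free. The sign $\sum_\alpha$ always means a sum over a real orthonormal basis of $\cH$.

The following is a consequence of Quillen's curvature formula \cite{Qu}, worked out by Takhtajan-Zograf \cite{TZ}.

\begin{theo}\label{th:TZ}
There are constants $\kappa>0$ and $\kappa'$, depending only on $r$, such that $\omega=\kappa\,\omega_{L^2}$ lies in $2\pi c_1(M)$ and $h-\kappa'\log\det\Box$ is constant on $M$. Here $\det$ is the zeta-regularized determinant.
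\end{theo}

The factor $\kappa$ is harmless, and we take norms on $M$ in the $L^2$-metric.

Let $k_t(\rho)$ be the heat kernel of $\HH$ at distance $\rho$. We use the standard bounds $k_t(\rho)\le Ct^{-1}e^{-\rho^2/8t}$ and, for $t\ge1$, $k_t\le Ce^{-t/4}$ (cf. \cite{Bu}). The Green function of $\HH$ is $G_\HH=\int_0^\infty k_t\,dt=\frac1{2\pi}\log\coth(\rho/2)$. The heat kernel of $\Box$ is
\begin{equation}\label{eq:images}
K^A_t(y,y')\,=\,\sum_{\gamma\in\Gamma}k_t(\dist(y,\gamma y'))\,{\rm hol}(\gamma),
\end{equation}
where the holonomies are orthogonal. So $|K_t^A|$ is at most the scalar heat kernel $K_t$ of $\Sigma$. Since $K_1\le C$ and $\lambda_1(\Sigma)\ge1/8$, we obtain for $t\ge1$
\begin{equation}\label{eq:heat}
\sum_ie^{-t\tau_i}|\phi_i(y)|^2\,\le\,C\,(g^{-1}+e^{-t/8}),\qquad{\rm hence}\qquad\sum_ie^{-T\tau_i/2}\le C .
\end{equation}
In particular, the kernel of $Ge^{-T\Box}$ is bounded by $C/(g\tau)$, and consequently
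\begin{equation}\label{eq:L1}
\int_\Sigma|G(x,y)|\,dy\,\le\,T+C/\tau .
\end{equation}

Fix $R>0$ and trivialize $\fa$ on the ball $B_R(x)$ by parallel sections. Put
$$W(y,y')=\int_0^T(K_t^A-k_t\,{\rm Id})(y,y')\,dt,\qquad y,y'\in B_R(x).$$
In \eqref{eq:images}, the terms with $0<\dist(x,\gamma x)\le20T$ contribute at most $C_R\,\fe(x)$ to $W$, because $G_\HH(\rho)\le Ce^{-\rho}$ for $\rho\ge1$. For $\rho\ge19T$ we have $\int_0^Tk_t(\rho)\,dt\le Ce^{-2\rho}$, and a ball of radius $\rho$ contains at most $Ce^\rho$ points of an orbit. Hence, on $B_R(x)\times B_R(x)$,
\begin{equation}\label{eq:W}
|W|\le C_R\Big(\fe(x)+\frac1g\Big),\qquad |G-G_\HH\,{\rm Id}|\le C_R\Big(\fe(x)+\frac1g+\frac1{g\tau}\Big).
\end{equation}

We introduce the $\fa$-valued forms
$$j_t=\sum_ie^{-t\tau_i}[\phi_i,d\phi_i],\quad J=\int_0^\infty j_t\,dt,\quad J_T=\int_T^\infty j_t\,dt,\quad b=\sum_\alpha[\alpha\wedge\alpha].$$

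\begin{lemm}\label{le:J}
We have $b=-2\,dJ$, and
\begin{equation}\label{eq:J}
\|J_T\|^2\le\frac C{g\tau},\qquad\|J\|^2\le o(1)+\frac C{g\tau},\qquad|\nabla h|^2\le o(1)+\frac C{g\tau}.
\end{equation}
\end{lemm}

\begin{proof}
Put $w_i=e^{-T\tau_i}/\tau_i$. By the Cauchy-Schwarz inequality and \eqref{eq:heat},
$$\|J_T\|^2\,\le\,C\,\sup_\Sigma\Big(\sum_iw_i|\phi_i|^2\Big)\sum_iw_i\tau_i\,\le\,\frac C{g\tau}.$$
The form $j_t$ is obtained by differentiating $K_t^A(y,y')$ in $y'$, putting $y'=y$ and applying the Lie bracket $\fk\otimes\fk\to\fk$. The bracket kills the identity tensor, so $|J-J_T|(x)\le C|\nabla_{y'}W|(x,x)$. Now $\Box_{y'}W=k_T{\rm Id}-K_T^A$ is $O(1/g)$. By \eqref{eq:W} and the interior gradient estimate, $|J-J_T|\le C(\fe+1/g)$. As $\int\fe^2\to0$, this gives the bound on $J$.

The derivative of $\tr e^{-t\Box}$ in the direction of any $1$-form $\beta$ is
\begin{equation}\label{eq:first}
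-2t\sum_ie^{-t\tau_i}\langle[\beta,\phi_i],d\phi_i\rangle\,=\,-2t\,\langle\beta,j_t\rangle .
\end{equation}
The term $\gamma=1$ of \eqref{eq:images} does not depend on $A$. So, up to a constant, $\log\det\Box$ is the integral against $-dt/t$ of the trace of the remaining terms. Therefore its gradient is $2PJ$, and the bound on $\nabla h$ follows from Theorem \ref{th:TZ}.

Finally, an orthonormal eigenbasis for $1$-forms consists of the $\alpha$, the $d\phi_i/\sqrt{\tau_i}$ and the $*d\phi_i/\sqrt{\tau_i}$. Applying $[\,\cdot\wedge\cdot\,]$ to the heat kernel on $1$-forms along the diagonal, we get
$$b+2\sum_i\frac{e^{-t\tau_i}}{\tau_i}\,[d\phi_i\wedge d\phi_i]\,=\,b+2\,d\int_t^\infty j_s\,ds .$$
This heat kernel is again a sum over $\Gamma$. The bracket kills the term $\gamma=1$, and the sum of the others tends to $0$ as $t\to0$. So $b=-2\,dJ$.
\end{proof}

\begin{lemm}\label{le:B}
We have $\sum_\alpha|\alpha|^2\le C$ and $|b|\le C$ on $\Sigma$. For any section $\phi$ of $\fa$,
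$$\sum_\alpha\|[\alpha,\phi]\|^2\,\ge\,c\,\|\phi\|^2-o(1)\,g\,\sup|\phi|^2 .$$
\end{lemm}

\begin{proof}
Regard $B(y)=\sum_\alpha\alpha(y)\otimes\alpha(y)$ as an operator on $\fa_y\otimes T_y^*\Sigma$. Apply the mean value inequality in the Poincar\'e disc centered at $y$, on a ball of hyperbolic radius $\sys(\Sigma)/2$. This gives $B\le\frac{1+\delta}{4\pi}{\rm Id}$ with $0<\delta=o(1)$, and hence the first two bounds.

We have $\int_\Sigma\tr B=2n$, and $\Sigma$ has area $4\pi(g-1)$. So the non-negative operator $\frac{1+\delta}{4\pi}{\rm Id}-B$ has total trace $2n\delta$. With $q=(\ad\phi)^*\ad\phi$, we get
$$\sum_\alpha\|[\alpha,\phi]\|^2=\int_\Sigma\tr(qB)\,\ge\,\frac1{4\pi}\int_\Sigma\tr q-2n\delta\,\sup|q| .$$
Since $\fk$ is semisimple, $\tr q\ge c|\phi|^2$. The lemma follows.
\end{proof}

\section{A Hardy inequality}

The estimates of the last section are useful only where $\tau$ is not too small. In this section, we show that functions of moderate energy cannot concentrate on the rest of $M$.

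\begin{prop}\label{pr:hardy}
For any Lipschitz function $f$ on $M$,
\begin{equation}\label{eq:hardy}
\int_M\frac{f^2}\tau\,\le\,CT\int_Mf^2\,+\,\frac Cg\int_M|\nabla f|^2 .
\end{equation}
\end{prop}

\begin{proof}
Consider the part of $\log\det\Box$ which comes from large time,
$$\Phi(A)=-\int_T^\infty\tr e^{-t\Box}\;\frac{dt}t .$$
It is also defined for nearby connections which are not projectively flat. By \eqref{eq:first}, $D\Phi(\beta)=2\langle\beta,J_T\rangle$, so $|\nabla\Phi|^2\le C/(g\tau)$. We claim that
\begin{equation}\label{eq:lap}
{\rm div}\,\nabla\Phi\,\ge\,\frac c\tau-CT .
\end{equation}
Given this, multiply by $f^2$ and integrate by parts:
$$c\int\frac{f^2}\tau\,\le\,CT\int f^2+C\Big(\int|\nabla f|^2\Big)^{1/2}\Big(\int\frac{f^2}{g\tau}\Big)^{1/2}.$$
This implies \eqref{eq:hardy}.

To prove the claim, lift the geodesic of $M$ with initial velocity $\alpha$ to a path of connections with harmonic velocity. Let $\beta_\alpha$ be its initial acceleration, so $P\beta_\alpha=0$. Differentiating the equations $d\dot A=0$ and $d^*\dot A=0$ gives $d\beta_\alpha=-[\alpha\wedge\alpha]$ and $d^*\beta_\alpha=0$. By Lemma \ref{le:J}, $\sum_\alpha\beta_\alpha$ is the coexact part of $2J$. Hence,
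\begin{equation}\label{eq:acc}
\Big|\,{\rm div}\,\nabla\Phi-\sum_\alpha D^2\Phi(\alpha,\alpha)\Big|\,\le\,4\,\|J\|\,\|J_T\|\,\le\,C+\frac C{g\tau}.
\end{equation}
Along the line $A+s\alpha$, the second derivative of $\Box$ is $2(\ad\alpha)^*\ad\alpha$. Since $d^*\alpha=0$, its first derivative is $\Box_\alpha\phi=-2\sum_l[\alpha_l,\nabla_l\phi]$, in an orthonormal frame of $\Sigma$. Duhamel's formula gives $\sum_\alpha D^2\Phi(\alpha,\alpha)=I_1-I_2$, where
$$I_1=2\sum_i\frac{e^{-T\tau_i}}{\tau_i}\sum_\alpha\|[\alpha,\phi_i]\|^2,$$
$$I_2=2\int_T^\infty\!\!\int_0^{t/2}\sum_{i,k}e^{-(t-s)\tau_i-s\tau_k}\sum_\alpha\langle\Box_\alpha\phi_i,\phi_k\rangle^2\,ds\,dt .$$

We always have $I_1\ge0$. If $\tau\le1/T$, then $\sup|\phi_1|^2\le C/g$ by \eqref{eq:heat}, and Lemma \ref{le:B} gives $I_1\ge c/\tau$.

For $I_2$, we observe that for all $s>0$,
$$\sum_ke^{-s\tau_k}\sum_\alpha\langle\Box_\alpha\phi_i,\phi_k\rangle^2\,\le\,C\,\tau_i\,(g^{-1}+e^{-s/8}).$$
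Indeed, for $s\le1$ the left side is at most $\sum_\alpha\|\Box_\alpha\phi_i\|^2\le C\tau_i$, by Lemma \ref{le:B}. For $s\ge1$, we use $\langle\Box_\alpha\phi_i,\phi_k\rangle=-2\langle\alpha,[d\phi_i,\phi_k]\rangle$. Bessel's inequality bounds the sum over $\alpha$ by $C\int|d\phi_i|^2|\phi_k|^2$, and \eqref{eq:heat} applies. Using \eqref{eq:heat} once more, we obtain
$$I_2\,\le\,C\sum_i\tau_i\int_T^\infty e^{-t\tau_i/2}\Big(1+\frac tg\Big)dt\,\le\,C+\frac C{g\tau}.$$
Since $g\to\infty$, these estimates and \eqref{eq:acc} give \eqref{eq:lap}.
\end{proof}

\section{The first eigenvalue}

In this section, we prove that $\lambda_1(\omega)\to\infty$. We first bound the spectrum of certain vector bundles on $M$, and then apply the bound to the differential of an eigenfunction.

Fix $x\in\Sigma$ and a unitary frame of $E_x$. If we divide the projectively flat connections only by the gauge transformations which are central at $x$, we get a principal $PU(r)$-bundle $Q\to M$. Its tangent vectors are closed $1$-forms modulo those $d\psi$ with $\psi(x)=0$. The harmonic forms define a connection on $Q$. We give $Q$ the probability measure induced by $\mu$ and the Haar measure.

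Let $\cV_x$ be the complexified adjoint bundle of $Q$. Its sections are equivariant maps $s:Q\to\fk\otimes\CC$, and the derivative of such an $s$ along $d\psi$ is $-[\psi(x),s]$.

Let $X$ and $Y$ be horizontal vector fields on $Q$. Their commutator is $D_XY-D_YX$. Differentiating $d^*Y=0$ gives $d^*D_XY=\sum_l[X_l,Y_l]$. So the vertical part of the commutator is $d\psi$, where
\begin{equation}\label{eq:curv}
\psi\,=\,2\,G\sum_l[X_l,Y_l].
\end{equation}
This is the curvature formula of Atiyah-Singer \cite{AS}. Taking $X=\alpha$, $Y=*\alpha$ and summing, we see that the contraction of the curvature of $\cV_x$ with $\omega$ is a fixed multiple of $\ad(G{*b})(x)$. The Bochner-Kodaira identity for sections then gives
\begin{equation}\label{eq:BK}
\|\nabla s\|^2\,\le\,2\,\|\nabla^{0,1}s\|^2+C\int_M|(G{*b})(x)|\,|s|^2 .
\end{equation}

Put $U=\{\tau>T^{-2}\}\subset M$. For each surface of our sequence, choose arbitrarily a point $x$ and a point of $Q$ over $U$. Parallel transport identifies $\fa$, over larger and larger balls about $x$, with the trivial bundle $\HH\times\fk$. Here $\HH$ is the unit disc with coordinate $z$, and $x$ corresponds to $0$.

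We say that $1$-forms on the surfaces {\it converge strongly} to an $L^2$-form on $\HH$ if they converge in $L^2_{loc}$ and their $L^2$-norms converge to the norm of the limit. The second condition says that no $L^2$-mass escapes to infinity. Let $P_\HH$ be the projection onto the $L^2$-harmonic forms on $\HH$.

\begin{lemm}\label{le:conv}
For any such choices, $\|J\|\to0$ and the following hold.

\noindent
(1) $G(x,\cdot)-G_\HH(0,\cdot)\,{\rm Id}\to0$ locally uniformly, and $G(x,\cdot)$ is uniformly bounded outside $B_1(x)$.

\noindent
(2) For $f\in C_c^\infty(\HH,\fk)$, the sections $Gf$ are uniformly bounded and converge locally uniformly to $G_\HH f$, and $dGf\to dG_\HH f$ strongly.

\noindent
(3) If $\eta\to\eta_\infty$ strongly, then $P\eta\to P_\HH\eta_\infty$ strongly. The kernel of $P$ converges locally uniformly to that of $P_\HH$.

\noindent
(4) $(G{*b})(x)\to0$.
\end{lemm}

\begin{proof}
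On $U$ we have $g\tau\to\infty$. So $\|J\|\to0$ by \eqref{eq:J}, and the local convergence in (1) and (2) follows from \eqref{eq:W}. The uniform bounds follow from the maximum principle, as the norm of a harmonic section is subharmonic. The difference $Gf-G_\HH f$ is harmonic on each fixed ball, so its derivatives also tend to $0$ locally. Since $\|dGf\|^2=\langle f,Gf\rangle\to\|dG_\HH f\|^2$, we get (2).

For a fixed smooth compactly supported $\eta$, the first assertion of (3) follows from \eqref{eq:P} and (2). The general case follows by approximation, since $\|P\|\le1$. The kernels of $P$ are harmonic in each variable and bounded by Lemma \ref{le:B}, so their weak convergence is locally uniform.

Finally, put $\psi=G{*b}=-2\,G{*dJ}$. Then $\|d\psi\|\le2\|J\|\to0$, and $|\langle\psi,f\rangle|\le2\|J\|\,\|dGf\|\to0$ for $f$ as in (2). Hence $\psi\to0$ in $L^2(B_1(x))$. Since $\Box\psi=*b$ is bounded, the $\psi$ are equicontinuous near $x$, and (4) follows.
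\end{proof}

As the choices were arbitrary, every limit deduced from this lemma is uniform in $x$ and in the point of $Q$ over $U$.

The next lemma is the key step. Its vector fields are a unitary counterpart of the familiar action of the loop algebra on bundles trivialized near $x$. Their commutators are used as in the usual lower bound for a magnetic Laplacian. The $k$-th Fourier mode contributes a multiple of $1/k$, and these contributions have infinite sum.

\begin{lemm}\label{le:key}
For any $\Lambda>0$, all but finitely many surfaces of the sequence have the following property: $\|\nabla s\|^2\ge\Lambda\|s\|^2$ for every $x$ and every Lipschitz section $s$ of $\cV_x$ with compact support in $U$.
\end{lemm}

\begin{proof}
We may assume that $s$ is smooth. Let $\eta$ be a fixed smooth $\fk$-valued $1$-form with compact support in $\HH$. By parallel transport from $x$, it defines an $\fa$-valued form $\eta_A$ on $\Sigma$. Then $X_\eta(A)=P\eta_A$ is a horizontal vector field on $Q$.

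Given $\alpha\in\cH$, write $\alpha=d\psi_\alpha$ on a ball about $x$ containing the support of $\eta$, with $\psi_\alpha(x)=0$. On this ball $\alpha$ is an infinitesimal gauge transformation fixing the frame, so $D_\alpha\eta_A=-[\psi_\alpha,\eta]$. Differentiating \eqref{eq:P}, we get
\begin{equation}\label{eq:DX}
P(D_\alpha X_\eta)\,=\,-P\big(\,[\psi_\alpha,\eta]+[\alpha,u]+*[\alpha,v]\,\big).
\end{equation}

\noindent
{\bf Step 1}: ${\rm div}\,X_\eta=o(1)$ over $U$.

The divergence is $\sum_\alpha\langle D_\alpha X_\eta,\alpha\rangle$. The second term of \eqref{eq:DX} is pointwise orthogonal to $\alpha$. The third term contributes $\langle v,*b\rangle$, whose absolute value is at most $2\|dv\|\,\|J\|\le2\|\eta\|\,\|J\|\to0$. The first term contributes $\langle\eta,\sum_\alpha[\psi_\alpha,\alpha]\rangle$. The form $\sum_\alpha[\psi_\alpha,\alpha]$ is obtained by applying the Lie bracket to the kernel of $P$ and integrating along radial segments in one variable. The kernel of $P_\HH$ is a scalar kernel times ${\rm Id}_\fk$, so its bracket vanishes. By Lemma \ref{le:conv} (3), this term tends to $0$ too.

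\vskip 0.1in
\noindent
{\bf Step 2}: The commutators.

For $k\ge1$, let $p_k^1$ and $p_k^2$ be the real and imaginary parts of $z^k/\sqrt{\pi k}$. The forms $\zeta_k^i=dp_k^i$ are an orthonormal basis of the real $L^2$-harmonic forms on $\HH$. Choose radial functions $\chi_k\in C_c^\infty(\HH)$ with $\int\chi_k|\zeta_k^i|^2=1$, and put $\theta_k^i=\chi_k\zeta_k^i$. Then $P_\HH\theta_k^i=\zeta_k^i$.

Let $\{e_a\}$ be an orthonormal basis of $\fk$, and let $X^i_{k,a}$ be the field $X_\eta$ for $\eta=\theta_k^i\,e_a$. It converges strongly to $\zeta_k^i\,e_a$, and also locally uniformly because it is harmonic. In particular, any fixed finite set of these fields is orthonormal up to $o(1)$.

Fix $k,a,a'$ and consider the sum of commutators of vector fields
$$Y\,=\,\sum_{i=1}^2\big(X^i_{k,a}X^i_{k,a'}-X^i_{k,a'}X^i_{k,a}\big).$$
Its horizontal part tends to $0$. To see this, let $u^i$ and $v^i$ be the functions on $\HH$ given by \eqref{eq:P} for $\theta^i_k$. By \eqref{eq:DX} and Lemma \ref{le:conv} (2), (3), this part converges strongly to
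$$-2\,[e_a,e_{a'}]\;P_\HH\sum_{i=1}^2\big(p_k^i\,\theta_k^i+u^i\,\zeta_k^i+v^i\,{*\zeta_k^i}\big).$$
A rotation of the disc acts on the index $i$ of $p,\theta,\zeta,u,v$ by one and the same orthogonal matrix. So the sum is invariant under rotations. No non-zero harmonic $1$-form on the disc is invariant under rotations, hence the limit vanishes.

The vertical part of $Y$ is given by \eqref{eq:curv}. We have
$$\int_\HH G_\HH(0,\cdot)\,|\zeta_k^i|^2\,=\,\frac k\pi\int_0^1\rho^{2k-1}\log\frac1\rho\,d\rho\,=\,\frac1{4\pi k}.$$
By Lemma \ref{le:conv} (1) and the convergence of the $X^i_{k,a}$, the vertical part is $d\psi$ with $\psi(x)\to[e_a,e_{a'}]/(\pi k)$. Writing $S=\ad[e_a,e_{a'}]$, we conclude that over $U$,
\begin{equation}\label{eq:Y}
\Big|\,Ys+\frac1{\pi k}\,Ss\,\Big|\,\le\,o(1)\,(|s|+|\nabla s|).
\end{equation}

\noindent
{\bf Step 3}: Summing over the modes.

Pair \eqref{eq:Y} with $Ss$, integrate over $Q$, and integrate by parts once in each term of $Y$. The operator $S$ is constant, and the divergences are $o(1)$ by Step 1. So
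$$\frac1{\pi k}\,\|Ss\|^2\,\le\,C\sum_i\big(\|X^i_{k,a}s\|^2+\|X^i_{k,a'}s\|^2\big)+o(1)\,(\|s\|^2+\|\nabla s\|^2),$$
where $C$ does not depend on $k$. Since $\fk$ is semisimple, $\sum_{a,a'}|[[e_a,e_{a'}],s]|^2\ge c|s|^2$. Fix $N$ and sum over $a,a'$ and $k\le N$. By the almost orthonormality of the fields,
$$c\,\Big(\sum_{k\le N}\frac1k\Big)\|s\|^2\,\le\,C\,\|\nabla s\|^2+o(1)\,(\|s\|^2+\|\nabla s\|^2),$$
with $c$ and $C$ independent of $N$. The lemma follows by choosing $N$ large.
\end{proof}

Now we remove the condition on the support.

\begin{prop}\label{pr:gap}
There are numbers $\Lambda\to\infty$ such that $\|\nabla^{0,1}s\|^2\ge\Lambda\|s\|^2$ for every $x\in\Sigma$ and every smooth section $s$ of $\cV_x$.
\end{prop}

\begin{proof}
Otherwise, along a subsequence, there are $x$ and $s$ with $\|s\|=1$ and $\|\nabla^{0,1}s\|$ bounded. Put $H=\int|s|^2/\tau$. By \eqref{eq:L1} and Lemma \ref{le:B}, $|G{*b}|\le C(T+1/\tau)$ everywhere. Applying \eqref{eq:hardy} to $|s|$ and using \eqref{eq:BK}, we get
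$$H\,\le\,CT+\frac Cg\,\big(\|\nabla^{0,1}s\|^2+T+H\big).$$
So $H\le CT$, and the integral of $|s|^2$ over $\{\tau\le3T^{-2}\}$ is at most $C/T\to0$.

Let $\chi$ be the function of $\tau$ which is $0$ for $\tau\le2T^{-2}$, is $1$ for $\tau\ge3T^{-2}$, and is linear in between. The function $\tau$ is Lipschitz. Almost everywhere, its derivative along $\alpha$ is $2\langle\alpha,[\phi_1,d\phi_1]\rangle$. By \eqref{eq:heat}, $|\nabla\tau|^2\le C\tau/g$ where $\tau\le1/T$, so $|\nabla\chi|^2\le CT^2/g\to0$.

Thus $\chi s$ has compact support in $U$, its norm tends to $1$, and $\|\nabla^{0,1}(\chi s)\|$ is bounded. By \eqref{eq:BK} and Lemma \ref{le:conv} (4), $\|\nabla(\chi s)\|$ is bounded too. This contradicts Lemma \ref{le:key}.
\end{proof}

\begin{coro}\label{co:gap}
We have $\lambda_1(\omega)\to\infty$.
\end{coro}

\begin{proof}
A $(1,0)$-form $\sigma$ on $M$ assigns to each $A$ a closed $(1,0)$-form on $\Sigma$ with values in $\fa\otimes\CC$. Its value $\sigma(x)$ is a section of $\cV_x$ tensored with the fixed line $K_\Sigma|_x$. The covariant derivative of this section along $\alpha$ is $(D_\alpha\sigma)(x)$.

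If $\alpha\in T^{0,1}M$, then $\alpha$ has type $(1,0)$ on $\Sigma$, so $d(D_\alpha\sigma)=-[\alpha\wedge\sigma]=0$. Being closed and of type $(1,0)$, the form $D_\alpha\sigma$ is harmonic, and so it equals the Levi-Civita derivative. Integrating Proposition \ref{pr:gap} over $x\in\Sigma$, we obtain
$$\|\bar\partial\sigma\|^2\,\ge\,c\,\Lambda\,\|\sigma\|^2 .$$
Take $\sigma=\partial f$, where $f$ is a first eigenfunction. In the norms of $\omega$, integration by parts gives $\|\bar\partial\partial f\|^2=\|\Delta f\|^2=\lambda_1(\omega)\|\partial f\|^2$. Hence $\lambda_1(\omega)\ge c\Lambda$.
\end{proof}

\section{Proving Theorem \ref{th:main}}

In this section, we first finish the proof of Theorem \ref{th:est}. In view of Corollary \ref{co:gap}, it remains to estimate $h$. We use the standard passage from a Poincar\'e inequality to exponential integrability.

Put $h_0=h-\int_Mh$. By \eqref{eq:J}, and \eqref{eq:hardy} with $f=1$, we have $\int|\nabla h|^2=o(1)$. By Corollary \ref{co:gap}, $h_0\to0$ in $L^2(\mu)$.

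Let $F=e^{ph_0}$ with $p=1$ or $2$. Using \eqref{eq:J} and \eqref{eq:hardy} again,
$$\int|\nabla F|^2\,\le\,o(1)\int F^2+\frac Cg\int\frac{F^2}\tau\,\le\,o(1)\int F^2+\frac C{g^2}\int|\nabla F|^2 .$$
So $\int|\nabla F|^2=o(1)\int F^2$, and the Poincar\'e inequality shows that $F/\|F\|\to1$ in $L^2(\mu)$. Since $F\to1$ in measure, we have $\|F\|\to1$, and therefore $F\to1$ in $L^2(\mu)$.

The normalization $\int e^h=1$ now forces $\int h\to0$. Hence $h\to0$ and $e^{2h}\to1$ in $L^2(\mu)$. For all real $y$ we have $y^2e^{2y}\le y^2+(e^{2y}-1)^2$, so
$$\int_Mh^2\,(1+e^{2h})\,d\mu\,\to\,0 .$$
Proposition \ref{pr:crit} now gives the K\"ahler-Einstein metrics, and Theorem \ref{th:est} is proved.

To apply it, we need the following lemma, which is proved in the Appendix.

\begin{lemm}\label{le:exist}
(1) A sequence of surfaces with $g\to\infty$, $\lambda_1(\Sigma)\ge1/8$ and $\sys(\Sigma)\ge(1+\epsilon)\log g$, for a fixed $\epsilon>0$, is admissible.

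\noindent
(2) There is an admissible sequence which contains a surface of every sufficiently large genus.
\end{lemm}

Corollary \ref{co:arith} follows from (1) and Theorem \ref{th:est}. By (2), for each sufficiently large $g$ there is a curve $\Sigma$ of genus $g$ for which all $SU_\Sigma(r,L)$ are K\"ahler-Einstein. Here we recall that, up to isomorphism, $SU_\Sigma(r,L)$ depends only on $\Sigma$ and on $\deg L$ modulo $r$.

For each of these finitely many residues $e$, the manifolds $SU_\Sigma(r,{\mathcal O}(e\,x))$ form a smooth projective family over the moduli space of pointed curves $(\Sigma,x)$ with a level structure. All of them have finite automorphism groups \cite{NR}. In such a family, the existence of a K\"ahler-Einstein metric is equivalent to K-stability \cite{T97,T15,CDS}, and it is a Zariski open condition \cite{Do,Od}. So the curves satisfying it for all $e$ form a Zariski open set, which we have shown to be non-empty. Theorem \ref{th:main} is proved.

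\section{Appendix: The proof of Lemma \ref{le:exist}}

We begin with a counting estimate. Let $\rho\ge4$, and suppose that at most $m$ elements $\gamma\in\Gamma$ satisfy $\dist(x,\gamma x)<\rho$. For $\ell\ge\rho$, consider the points of $\Gamma x$ whose distance from $x$ lies in $[\ell,\ell+1]$. Project them radially to the circle of radius $\ell-\rho/2+2$ about $x$. Two points which project to the same arc of length $1$ are less than $\rho$ apart. So there are at most $Cm\,e^{\ell-\rho/2}$ such points, and
\begin{equation}\label{eq:count}
\sum_{\rho\le\dist(x,\gamma x)\le20T}e^{-\dist(x,\gamma x)}\,\le\,C\,m\,T\,e^{-\rho/2}.
\end{equation}
For (1), take $\rho=\sys(\Sigma)$ and $m=1$. Then $\fe\le CTg^{-(1+\epsilon)/2}$, and $\int\fe^2\le CT^2g^{-\epsilon}$, as required.

For (2), we choose $\Sigma$ at random with respect to the Weil-Petersson probability measure in genus $g$. Let $N(\ell)$ be the number of primitive closed geodesics of length at most $\ell$, and let $N^s(\ell)$ count the simple ones. An event is {\it typical} if its probability tends to $1$ as $g\to\infty$. We use the following known results.

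\vskip 0.1in
\noindent
{\bf R1}. Typically, $\lambda_1(\Sigma)\ge1/8$ \cite{WX1,LW}.

\vskip 0.05in
\noindent
{\bf R2}. Typically, all primitive closed geodesics of length less than $\frac12\log g$ are simple, and for each $x$ the $\gamma$ with $\dist(x,\gamma x)<\frac14\log g$ lie in a cyclic group \cite{MT}.

\vskip 0.05in
\noindent
{\bf R3}. The expectation of $N^s(\ell)$ is at most $Ce^\ell$, uniformly in $\ell$ and in large $g$. This follows from Mirzakhani's integration formula and volume bounds \cite{Mi}.

\vskip 0.05in
\noindent
{\bf R4}. For each fixed $a\ge1/2$, typically $N(a\log g)\le2N^s(a\log g)$ \cite[Theorem 4]{WX2}.

\vskip 0.05in
\noindent
{\bf R5}. The numbers of primitive closed geodesics with lengths in finitely many fixed disjoint bounded intervals $I$ converge jointly in distribution to independent Poisson variables, with means $\int_I(\cosh t-1)\,dt/t$ \cite{MP}.
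\vskip 0.1in

Apply R2, R3, R4 and Markov's inequality at the finitely many lengths $\frac i{100}\log g\le20T$. Since $N$ is increasing, typically
\begin{equation}\label{eq:N}
N(\ell)\,\le\,2\,g^{1/50}\,e^\ell\qquad{\rm for\ all}\ \ell\le20T .
\end{equation}

Next fix a large integer $s$. By R5, the probability that $\sys(\Sigma)>s$ tends to some $p_s>0$. Consider the event
\begin{equation}\label{eq:event}
\sys(\Sigma)>s\quad{\rm and}\quad N^s(i+1)-N^s(i)\le e^{3i/2}\ \ {\rm for\ all\ integers}\ i\ge s.
\end{equation}
If we impose the second condition only for $i<s'$, then R5 shows that the lower limit of its probability is at least $p_s(1-\sum_{i\ge s}e^{1-i/2})\ge p_s/2$, for any $s'$. By R3, the probability that it fails for some $i\ge s'$ is at most $Ce^{-s'/2}$. Choosing $s'$ large, we see that \eqref{eq:event} has probability at least $p_s/4$ for large $g$. So for every large $g$, there is a surface satisfying \eqref{eq:N}, \eqref{eq:event} and the conclusions of R1 and R2.

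We estimate $\fe$ on this surface. Let $\gamma$ be primitive of length $\ell\ge1$, and let $x$ be at distance $w$ from its axis. Then
$$\sinh\big(\dist(x,\gamma^kx)/2\big)\,=\,\sinh(|k|\ell/2)\,\cosh w .$$
So for $k\ne0$, $e^{-\dist(x,\gamma^kx)}$ is comparable to $e^{-|k|\ell}/\cosh^2w$. The area element of the cylinder $\langle\gamma\rangle\backslash\HH$ is $\cosh w\,dw\,dy$, with $0\le y\le\ell$. Unfolding onto these cylinders and using \eqref{eq:N}, we get
$$\int_\Sigma\fe\,\le\,C\sum_{\ell\le20T}\ell\,e^{-\ell}\,\le\,CT^2g^{1/50}.$$
Here and below, the sums run over the lengths of primitive closed geodesics.

Put $\rho=\frac14\log g$ and write $\fe=\fe_1+\fe_2$, where $\fe_1$ collects the terms with $\dist(x,\gamma x)<\rho$. By R2, these terms come from the powers of one primitive element $\gamma_x$, and there are at most $C\rho$ of them. So \eqref{eq:count} gives $\fe_2\le CT^2g^{-1/8}$, and hence
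$$\int_\Sigma\fe_2^2\,\le\,CT^4g^{1/50-1/8}\,\to\,0 .$$
On the other hand, $\fe_1(x)\le Ce^{-\dist(x,\gamma_xx)}\le Ce^{-s}$ wherever $\fe_1(x)\neq0$. Unfolding again, and using R2 and \eqref{eq:event},
$$\int_\Sigma\fe_1^2\,\le\,C\sum_{\ell<\rho}\ell\,e^{-2\ell}\,\le\,C\sum_{i\ge s}(i+1)\,e^{-i/2}.$$
Both bounds on $\fe_1$ tend to $0$ as $s\to\infty$. Letting $s$ tend to infinity sufficiently slowly with $g$, we obtain the admissible sequence in (2).

\end{document}
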